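\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbc{{\mathbb C}}
\def\bbp{{\mathbb P}}
\def\bbr{{\mathbb R}}
\def\bbz{{\mathbb Z}}
\def\cald{{\mathcal D}}
\def\cale{{\mathcal E}}
\def\calf{{\mathcal F}}
\def\call{{\mathcal L}}
\def\calx{{\mathcal X}}
\def\caly{{\mathcal Y}}
\def\ddb{i\partial\bar\partial}
\def\tN{\widetilde N}

\begin{document}

\title{Sasaki Surgery and the Stable Existence of Constant Scalar Curvature Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which Sasaki manifolds carry some Sasaki metric of constant scalar curvature (cscS). Our main result, Theorem \ref{main}, says that every compact Sasaki manifold $M$ of dimension $2n+1\geq 5$ does so after surgery on any sufficiently large number of Reeb orbits. No stability hypothesis is made. If $M$ is simply connected, it follows that its connected sum with $k$ copies of a suitable $S^{2n-1}$-bundle over $S^2$ is cscS for all large $k$ (see Corollary \ref{sum}). If $M$ is positive, the new manifolds are links of scalar-flat K\"ahler cones. We also use K-stability to show that some modification of $M$ is necessary in general: in each odd dimension at least five there is a Sasaki manifold on which no Sasakian structure is extremal.
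\end{abstract}

\maketitle

\section*{Introduction}

Sasaki metrics of constant scalar curvature are usually sought in the Sasaki cone of a fixed CR structure. The $S^3_{\bf w}$ join of Boyer and T{\o}nnesen-Friedman \cite{BT22} is a successful instance of this approach. From a quasi-regular cscS manifold it produces, two dimensions higher, a Sasaki cone containing a cscS ray. Like the constructions of \cite{Hal23,ALP26}, it needs a canonical metric as input. There is a reason for this, since existence in a given cone is a stability property \cite{CS18,JP26}. Some cones contain no extremal metric \cite{BvC18,BHLT23}, and a join can destroy existence as well as create it \cite{BT26}. Behind these results lies a question of differential topology. \emph{If a manifold has a Sasakian structure, does it have one of constant scalar curvature?} In dimension three it does \cite{Bel01}. We show that in every higher dimension the answer is no (Theorem \ref{obstruction}), but that it is yes stably (Theorem \ref{main}). In particular, a simply connected manifold becomes cscS after connected sum with enough sphere bundles $S^{2n-1}\to W\to S^2$ if and only if it becomes Sasakian after such a connected sum.

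The prototype for a result of this kind is Taubes' theorem on anti-self-dual metrics \cite{Tau92}. In K\"ahler geometry there are the theorems of Kim, LeBrun and Pontecorvo \cite{KLP97} and of Arezzo and Pacard \cite{AP06}, and the expectation, usually associated with Donaldson and Tian, that blowing up many points removes all obstructions. However, no theorem about ordinary small blow-ups answers our question. A K\"ahler class can be rescaled freely, whereas an Euler class cannot. If $M$ is the circle bundle of $L^{-1}$, a small blow-up has Euler class $d\,c_1(L)-\sum E_i$ with $d$ large. Its circle bundle comes from $M/\bbz_d$ and not from $M$. For the round sphere of dimension at least seven, for example, it has $H^4=\bbz_d$. To keep the topology of $M$ we use the class $c_1(L)-\frac1m\sum E_i$, which is integral only if the $E_i$ are branch divisors of ramification index $m$. So the cone angle $2\pi/m$ must go to zero together with the size of $E_i$, and there is no fixed local model. The models develop a collapsing cusp, along which the linearized operator degenerates. The key estimate, Proposition \ref{linear}, shows that this costs only a power of $\log m$.

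We perform about $m^{n-1}$ surgeries at once, with a density chosen to cancel the scalar curvature of an arbitrary initial metric. Their combined effect adds a positive term to the Lichnerowicz operator, and this is why no stability is needed. The phenomenon resembles the ``strange term'' of Cioranescu and Murat \cite{CM97}. The gluing of a scalar-flat model goes back to \cite{AP06}. The models come from the momentum construction \cite{HS02}, and they lie between the Burns--Simanca metric \cite{Sim91} and the cusp metric of \cite{FYZ16}. The latter was glued into manifolds that already have constant scalar curvature by Feng \cite{Fen24}.

\section{Brief Review of Sasaki Geometry}

Sasaki manifolds are compact and connected, of dimension $2n+1$ with $n\geq2$. We use the following facts from Chapter 7 of \cite{BG08}. Every Sasakian structure is a smooth limit of quasi-regular ones. We scale a quasi-regular structure so that its Reeb flow is an effective action of $\bbr/2\pi\bbz$. The quotient is then a K\"ahler orbifold $(N,\omega)$, whose branch divisor is understood as part of $N$. The manifold $M$ is the circle bundle of $L^{-1}$ for a holomorphic orbi-line bundle $L$ with $[\omega]=2\pi c_1(L)$. Conversely, if the circle bundle of such an $L$ is smooth, each K\"ahler form in $2\pi c_1(L)$ defines a Sasakian structure on it. This structure is cscS exactly when the K\"ahler form has constant scalar curvature.

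We write $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$, $dV=\omega^n/n!$, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$, $S(\omega)=g^{j\bar k}R_{j\bar k}$ and $\omega_\varphi=\omega+\ddb\varphi$. The derivative of $\varphi\mapsto S(\omega_\varphi)$ at $0$ is $-\call_\omega$, where
$$\call_\omega\varphi=\Delta^2\varphi+R^{j\bar k}\varphi_{j\bar k}.$$
Put $\cald\varphi=\bar\partial\nabla^{1,0}\varphi$. For real $\varphi$ with compact support we have \cite[Chapter 4]{Sze14}
\begin{equation}\label{ibp}
\int\varphi\,\call_\omega\varphi=\int|\cald\varphi|^2-\int\varphi\,{\rm Re}\langle\partial S,\partial\varphi\rangle,\qquad \int\call_\omega\varphi=\int S\,\Delta\varphi .
\end{equation}
For a small closed $(1,1)$-form $h$, the formula for the Ricci form of $\omega+h$ gives
\begin{equation}\label{expand}
S(\omega+h)=F_0(h)*{\rm Ric}(\omega)+F_1(h)*\nabla^2h+F_2(h)*\nabla h*\nabla h .
\end{equation}
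Here the $F_j$ are universal smooth tensor functions and $*$ denotes a contraction.

\section{The Surgery Construction}

\subsection{The Construction}
Let $p_1,\dots,p_k$ be distinct points in the orbifold regular locus of $N$. Let $\pi:\tN\to N$ be the blow-up at these points, with ramification index $m$ along each exceptional divisor $E_i$. Put
$$\widetilde L=\pi^*L\otimes\mathcal O\Bigl(-\frac1m\sum E_i\Bigr),$$
and let $M_{k,m}$ be the circle bundle of $\widetilde L^{-1}$.

\begin{lemma}\label{surgery}
$M_{k,m}$ is a smooth manifold, obtained from $M$ by surgery on the $k$ Reeb orbits over the $p_i$. The framing differs from the Reeb invariant framing by $nm\in\bbz_2=\pi_1(SO(2n))$.
\end{lemma}

\begin{proof}
Near $p_i$ choose coordinates $(z,u)\in\bbc^n\times\bbc^*$ on $L^{-1}$ minus its zero section. The corresponding part of $\widetilde L^{-1}$ is an open subset of $(\bbc^n\setminus0)\times\bbc$, with coordinates $y=u^mz$ and $v=1/u$, on which $\bbc^*$ acts with weights $(m,\dots,m,-1)$. So it is smooth. Passing to circle bundles, we remove $\{|z|\leq1,\ |u|=1\}=D^{2n}\times S^1$ and insert $\{|y|=1,\ |v|\leq 1\}=S^{2n-1}\times D^2$. The gluing map is $(z,u)\mapsto(u^mz,1/u)$, and the loop $u\mapsto u^mI_n$ represents $nm$.
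\end{proof}

\subsection{Some Elementary Topology}
The principal orbits with their invariant framings are all isotopic. So the diffeomorphism type of $M_{k,m}$ depends only on $k$ and the parity of $nm$. Recall that there are two linear $S^{2n-1}$-bundles over $S^2$.

\begin{lemma}\label{top}
If the principal orbits are null-homotopic, then $M_{k,m}$ is diffeomorphic to $M\#kW$, where $W$ is one of these two bundles. Changing the parity of $nm$ exchanges the bundles. If $M$ is simply connected and not spin, both bundles give the same manifold.
\end{lemma}

\begin{proof}
Since $\dim M\geq5$, the orbits are isotopic to standard circles in disjoint balls. Surgery on such a circle is connected sum with one of the two bundles, according to the framing. If $M$ is simply connected and not spin, sweeping a circle over a $2$-sphere on which $w_2\neq0$ changes its framing.
\end{proof}

\section{The Local Model}

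Let $Z$ be the blow-up of $\bbc^n$ at the origin, with ramification index $m$ along the exceptional divisor $E$. We take $m$ large and put $\beta=1/m$. We fix a H\"older exponent $\alpha\in(0,\frac12)$. Constants in this section depend on $n$ and $\alpha$, but never on $m$. We write $a\asymp b$ when $a/b$ lies between two positive constants.

\subsection{The Transverse K\"ahler Structure}
For $\tau\geq1$ set $x=\tau-1$ and
$$\Theta(\tau)=\tau^{1-n}\bigl(\tau^n-n\tau+n-1+\beta(\tau-1)\bigr).$$
Then $\Theta(1)=0$, $\Theta'(1)=\beta$ and $\Theta''(1)=(n-1)(n-2\beta)$. Moreover $\Theta>0$ for $\tau>1$, and $\Theta\asymp x(x+\beta)$ for $x\leq4$. Put $s=\log|z|^2$. Define $\tau(s)$ by $d\tau/ds=\Theta(\tau)$ and $\tau e^{-s}\to1$ as $s\to\infty$, and let $\Phi(s)$ be a primitive of $\tau(s)$. With $\omega_{FS}=\ddb s$, define
$$\omega_Z=\ddb\Phi=\tau\,\omega_{FS}+\Theta\, i\partial s\wedge\bar\partial s .$$
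The determinant of this metric is $\tau^{n-1}\Theta e^{-ns}$. So its Ricci form has a potential with $s$-derivative
$$n-\tau^{1-n}(\tau^{n-1}\Theta)'=(n-\beta)\tau^{1-n}.$$
The Ricci eigenvalues are therefore $(n-\beta)\tau^{-n}$ horizontally and $-(n-1)(n-\beta)\tau^{-n}$ vertically. Thus $\omega_Z$ is scalar-flat. We write $\call_Z$ for $\call_{\omega_Z}$.

Integrating $1/\Theta-1/\tau=(n-\beta)\tau^{-n}+O(\tau^{-n-1})$ gives
\begin{equation}\label{asym}
\tau=|z|^2+\frac{n-\beta}{n-1}|z|^{4-2n}+O(|z|^{2-2n}),
\end{equation}
and this expansion may be differentiated. On any region $x\geq c>0$ we have $\tau\asymp|z|^2$, and $\omega_Z$ is uniformly equivalent to $\omega_0=\ddb|z|^2$. Near $E$ the circles $\{e^{it}z\}$ have length $O(x+\beta)$, so the injectivity radius is not bounded below. We use quasi-coordinates in the manner of Cheng and Yau \cite{CY80}.

\begin{lemma}\label{charts}
The form $\omega_Z$ extends to an orbifold metric on $Z$, and $\Phi-s$ is smooth near $E$. For each $q\in Z$ there is a holomorphic map $f_q$ from the ball of radius $2$ in $\bbc^n$ to $Z$, locally an orbifold chart, with $f_q(0)=q$ and the following properties.
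\begin{enumerate}
\item $\tau(q)^{-1}f_q^*\omega_Z$ is uniformly equivalent to $\omega_0$ and has bounded derivatives of all orders.
\item On the image of $f_q$ we have $x+\beta\asymp x(q)+\beta$.
\item If $x(q)<1$, then $f_q$ is at most $C/(x(q)+\beta)$ to one. The functions $z_j$ and $x/(x(q)+\beta)$, and the vector field $(x(q)+\beta)^{-1}\sum z_j\partial_{z_j}$, are bounded in this chart together with all derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x(q)\geq1$, take an affine map of scale $c|z(q)|$. Otherwise put $x_q=x(q)$, and use the $U(n)$ symmetry to write $z=\zeta\,(1,y)$ with $y(q)=0$.

Suppose $x_q\geq\beta$. Use the coordinates $(\xi,y)$ given by $\zeta=\zeta(q)e^{\xi/x_q}$, and put
$$\varsigma=x_q(s-s(q))=2\,{\rm Re}\,\xi+x_q\log(1+|y|^2).$$
The function $\hat x=x/x_q$ solves $d\hat x/d\varsigma=x_q^{-2}\Theta(1+x_q\hat x)$ with $\hat x(0)=1$. Near $\hat x=1$ the right hand side is uniformly smooth and comparable to $1$. Moreover $\omega_Z=\tau\omega_{FS}+x_q^{-2}\Theta\,i\partial\varsigma\wedge\bar\partial\varsigma$.

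Suppose $x_q<\beta$. Use the orbifold coordinates $(t,y)$ given by $\zeta=c_\beta t^m$. Choose $c_\beta$ so that $u=|t|^2(1+|y|^2)^\beta$ equals $1$ where $x=\beta$. The function $\hat x=x/\beta$ solves
$$u\,\frac{d\hat x}{du}=\beta^{-2}\Theta(1+\beta\hat x)=\hat x\,(1+O(\hat x)),$$
with uniformly smooth right hand side. So $\hat x$ is a uniformly smooth function of $u\in[0,1+c]$, with derivative bounded below. We have $d(\Phi-s)/du=\hat x/u$ and $\omega_Z=\tau\omega_{FS}+\frac{d\hat x}{du}\,u^{-1}i\partial u\wedge\bar\partial u$, which is smooth and uniformly positive.

In both cases a coordinate ball of small fixed radius about $q$ has the stated properties. The bounds on $z_j$ follow from the Cauchy estimates.
\end{proof}

We write $\|v\|_{j,\alpha;q}$ for the $C^{j,\alpha}$ norm of $f_q^*v$ on the unit ball. By (1), interior elliptic estimates hold uniformly in these charts.

\subsection{The Linear Estimate}
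Put $\ell=\log m$. Fix $x_0\in(0,\frac14)$, depending only on $n$, such that $\Theta''\geq\frac12$ for $x\leq2x_0$.

\begin{lemma}\label{hardy}
If $v$ is real, smooth and supported in $\{|z|<4m\}$, then $\|v/\tau\|_{L^2}\leq C\ell\,\|\cald v\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $|z|=r_0$ and $|z|=r_1$ be the spheres $x=x_0/2$ and $x=x_0$. Then $r_0\asymp 1$ and $r_1-r_0\asymp1$. Let $f$ be a component of $\nabla^{1,0}v$ in the coordinates $z$. On a complex line with direction $e$ that avoids $\{|z|\leq r_0\}$, integration by parts gives $\int|\partial_ef|^2=\int|\bar\partial_ef|^2$. Through each point with $|z|\geq r_1$, such lines include all those with $|\langle e,z/|z|\rangle|<c$. Averaging over the lines gives
$$\int_{|z|\geq r_1}|df|^2\leq C\int_{|z|\geq r_0}|\bar\partial f|^2\leq C\|\cald v\|^2_{L^2}.$$
We now apply Hardy's inequality along rays twice. The second application loses $\ell^2$ when $n=2$, so we obtain
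\begin{equation}\label{outer}
\int_{x\geq x_0}\bigl(\tau^{-1}|dv|^2+\ell^{-2}\tau^{-2}v^2\bigr)\leq C\|\cald v\|_{L^2}^2 .
\end{equation}

The fibers $F$ of $Z\to\bbc\bbp^{n-1}$ are totally geodesic and have curvature $-\Theta''$. So the gradient $V=\nabla^{1,0}_F(v|_F)$ satisfies $|\bar\partial V|\leq|\cald v|$. Let $\chi$ be a function of $x$ equal to $1$ for $x\leq x_0$ and supported in $x<2x_0$. The Bochner--Kodaira identity on $F$ gives
$$\int_F\Theta''|\chi V|^2\leq\int_F|\bar\partial(\chi V)|^2.$$
Integrating over $\bbc\bbp^{n-1}$ and using \eqref{outer}, we find $\int_{x\leq2x_0}|V|^2\leq C\|\cald v\|_{L^2}^2$. Finally $x^2(\partial_xv)^2\leq C\Theta(\partial_xv)^2\leq C|V|^2$, and the volume form is comparable to $dx$ times a fixed measure. The inequality $\int(\chi v)^2dx\leq4\int x^2(\partial_x(\chi v))^2dx$ together with \eqref{outer} completes the proof.
\end{proof}

\begin{proposition}\label{linear}
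There is a linear map $\psi\mapsto v$ with the following property. If $\|\psi\|_{0,\alpha;q}\leq\tau(q)^{-n}$ for all $q$, then $\call_Zv=\psi$ on $\{|z|<4m\}$, and
$$\|v\|_{4,\alpha;q}\leq C\ell^5\,\tau(q)^{2-n}\qquad\text{whenever } |z(q)|\leq m^{1/3}.$$
\end{proposition}

\begin{proof}
Complete the smooth functions supported in $\{|z|<4m\}$ in the norm $\|\cald v\|_{L^2}$. On this region $\|\tau\psi\|_{L^2}\leq C\ell$. By \eqref{ibp}, Lemma \ref{hardy} and the Riesz representation theorem, there is a solution $v$, linear in $\psi$, with $\|v/\tau\|_{L^2}\leq C\ell^3$. Interior estimates and Lemma \ref{charts} give
\begin{align}
\|v\|_{4,\alpha;q}&\leq C\ell^3\tau^{1-n/2}&&\text{if } x\geq x_0/2,\ |z|\leq3m,\label{first}\\
\|v\|_{4,\alpha;q}&\leq C\ell^3(x+\beta)^{-1/2}&&\text{if } x\leq 2x_0.\label{second}
\end{align}
We improve these in turn.

\smallskip\noindent\emph{The Euclidean end.} If $n=2$, then \eqref{first} is the required bound. Let $n\geq3$, and let $\Delta_0$ be the flat Laplacian. By \eqref{asym} and \eqref{first}, $|\Delta_0^2v|\leq C\ell^3|z|^{-2n}$ in the region of \eqref{first}. Cut $v$ off between $x=x_0/2$ and $x=x_0$, and between $|z|=2m$ and $|z|=3m$. The outer cutoff produces an error $O(\ell^3m^{-2-n})$. Convolution with the fundamental solution $c|z|^{4-2n}$ of $\Delta_0^2$ gives
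$$|v|\leq C\ell^4|z|^{4-2n}+C\ell^3m^{2-n}\qquad\text{for } x\geq x_0,\ |z|\leq m .$$
For $|z|\leq m^{1/2}$ the first term dominates.

\smallskip\noindent\emph{The neck.} Let $\bar v$ be the average of $v$ under $z\mapsto e^{it}z$. The orbits have length $O(x+\beta)$, so \eqref{second} gives $|v-\bar v|\leq C\ell^3$. We regard $\bar v$ as a function on $[0,x_0]\times\bbc\bbp^{n-1}$. It satisfies \eqref{second}, and $\call_Z\bar v=\bar\psi$ is bounded.

Put $D=\partial_x\Theta\partial_x$ and $\Lambda=-\Delta_{FS}$. On invariant functions we have
$$\Delta=D+\tau^{-1}\bigl((n-1)\Theta\partial_x-\Lambda\bigr),\qquad \call_Z=\Delta^2+(n-\beta)\tau^{-n}(\Delta-nD).$$
In the charts, $D$ and $\Lambda$ are represented by second order operators with uniformly smooth coefficients. By Lemma \ref{charts}(3), $\call_Z$ therefore differs from
$$\call_0=(D-\Lambda)^2-n(n-1)D-n\Lambda$$
by an operator of order four with coefficients $O(x+\beta)$. So \eqref{second} gives $|\call_0\bar v|\leq C\ell^3$.

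The operators $D$ and $\Lambda$ commute, and with $d=n(n-1)/2$ we have
$$\call_0=(D-\lambda_+)(D-\lambda_-),\qquad\lambda_\pm=\Lambda+d\pm\sqrt{d^2+n^2\Lambda}.$$
Here $\lambda_+>0$ and $\lambda_+\lambda_-=\Lambda(\Lambda-n)$. The eigenvalues of $\Lambda$ are $j(j+n-1)$ with $j\geq0$, so $\lambda_-\geq0$.

Suppose that $y(x)$ takes values in a Euclidean space, that $\Theta y'\to0$ as $x\to0$, and that $\|(D-\lambda)y\|\leq A$ for a symmetric operator $\lambda\geq0$. For $\varepsilon>0$ the function $h=(\|y\|^2+\varepsilon)^{1/2}$ satisfies $Dh\geq-A$, hence $\Theta h'\geq-Ax$. It follows that
$$\|y(x)\|\leq\|y(x_0)\|+A\int_0^{x_0}\frac{x\,dx}{\Theta}\leq\|y(x_0)\|+CA\ell .$$
Let $\Pi$ be the projection of $L^2(\bbc\bbp^{n-1})$ onto finitely many eigenspaces of $\Lambda$. Apply this inequality first to $(D-\lambda_-)\Pi\bar v$ and then to $\Pi\bar v$. The condition at $x=0$ holds because $\bar v$ is $C^4$ on the orbifold. By \eqref{first} the values at $x_0$ are $O(\ell^3)$, independently of $\Pi$. We conclude that
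$$\sup_{x\leq x_0}\|\bar v(x,\cdot)\|_{L^2(\bbc\bbp^{n-1})}\leq C\ell^5 .$$
So $f_q^*v$ has $L^2$ norm $O(\ell^5)$ in each chart on the neck.

In both regions the interior estimates now give the stated bound.
\end{proof}

\section{CSC Metrics on the Quotient Orbifolds}

Put
$$\kappa_m=\frac{(2\pi)^n}{(n-1)!}\Bigl(n-\frac1m\Bigr)m^{1-n}.$$
This is the amount by which one surgery lowers the total transverse scalar curvature. In this section we prove the following.

\begin{theorem}\label{orb}
Let $(N,\omega)$ be a compact connected K\"ahler orbifold of complex dimension $n\geq2$, and let $J\subset(-\infty,\min S(\omega))$ be a compact interval. Suppose that $m$ is sufficiently large, and that $k$ is an integer with
$$\sigma:=\frac{1}{{\rm Vol}(N)}\Bigl(\int_NS(\omega)\,dV-k\kappa_m\Bigr)\in J .$$
Then there are $k$ regular points for which the class $\pi^*[\omega]-\frac{2\pi}m\sum[E_i]$ on $\tN$ contains an orbifold K\"ahler metric of constant scalar curvature. This constant is $\sigma+o(1)$ as $m\to\infty$.
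\end{theorem}

From now on constants may also depend on $N$, $\omega$ and $J$. We write $\kappa=\kappa_m$, $\epsilon=m^{-1/2}$ and $\mu=S(\omega)-\sigma$. Then $\mu\asymp1$ and $\int\mu\,dV=k\kappa$.

\subsection{The Points}
\begin{lemma}\label{points}
There are $\delta\asymp k^{-1/2n}$ and disjoint coordinate balls $\{|z|<4\delta\}$ in the regular locus, with centers $p_1,\dots,p_k$, such that $\omega(p_i)=\omega_0$ and
\begin{equation}\label{equi}
\Bigl|\kappa\sum_if(p_i)-\int_Nf\mu\,dV\Bigr|\leq C\delta^{1/2}\|f\|_{C^1}.
\end{equation}
The coordinates differ from those of a fixed finite atlas by affine maps with uniformly bounded distortion.
\end{lemma}

\begin{proof}
Put $t=k^{-1/4n}$, and let $V_j$ be the Voronoi cells of a maximal $t$-separated set. There are $O(t^{-2n})$ cells. Each has diameter at most $2t$ and contains a metric ball of radius $t/2$. In a uniformizing chart the singular locus is a finite union of proper linear subspaces, so each cell contains an embedded regular coordinate ball of radius $ct$. Choose integers $k_j\geq0$ with $\sum k_j=k$ and $|\kappa k_j-\int_{V_j}\mu|\leq\kappa$. Then $k_j\leq Ckt^{2n}$, so that ball contains $k_j$ disjoint balls of radius comparable to $k^{-1/2n}$. The error in \eqref{equi} is at most $C(t+\kappa t^{-2n})\|f\|_{C^1}$.
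\end{proof}

Note that
$$\delta^{2n}\asymp\kappa\asymp\epsilon^{2n-2},\qquad \delta/\epsilon\asymp m^{1/2n}\asymp\delta^{-1/(n-1)}.$$
We write $a\preceq b$ if $a\leq C\delta^{-j\alpha}b$, where $j$ depends only on $n$. In particular $\log m\preceq1$. Put
$$\nu=\frac1{4(n+4)},\qquad\theta=\frac{\nu^2}2 .$$
Only finitely many inequalities $\preceq$ occur below. We fix $\alpha$ so small that $j\alpha<\theta/4$ in all of them.

\subsection{The Function Spaces}
Over $\{|z|\leq3\delta\}$ we identify $\tN$ with part of $Z$ by $z\mapsto z/\epsilon$. There we use the charts of Lemma \ref{charts}, and put $r(q)=\epsilon\,\tau(q)^{1/2}$. We call a chart \emph{inner} if $x(q)<1$. Elsewhere we use balls of radius $c\delta$ in the fixed atlas, rescaled to unit size, and put $r(q)=\delta$. Define
$$\varrho=(\epsilon/r)^{2n-2},\qquad\text{so that}\qquad c\,r^2\leq\varrho\leq1 .$$
For a $(1,1)$-form $h$, let $h_q$ be the coefficient matrix of $r(q)^{-2}f_q^*h$ on the unit ball. We use the Banach spaces of forms and of functions with norms
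\begin{align*}
\|h\|_\calx&=\sup_q\bigl(\|h_q\|_{C^0}+\varrho^{-1/2}\|\partial h_q\|_{C^0}+\varrho^{-1}\|\partial^2h_q\|_{C^\alpha}\bigr),\\
\|\psi\|_\caly&=\sup_q\ \varrho^{-1}r^2\,\|\psi\|_{0,\alpha;q}.
\end{align*}
The following facts are immediate from the definitions and Lemma \ref{charts}.
\begin{enumerate}
\item[(a)] Pullback by $\pi$ is uniformly bounded from $C^{2,\alpha}(N)$ to $\calx$ and from $C^\alpha(N)$ to $\caly$.
\item[(b)] If $\|h_q\|_{C^{2,\alpha}}\leq\varrho(q)$ for all $q$, then $\|h\|_\calx\leq C$.
\item[(c)] If $\psi$ vanishes on all the balls $\{|z|\leq\delta/4\}$, then $\|\psi\|_{C^\alpha(N)}\preceq\|\psi\|_\caly$.
\item[(d)] On forms $g$ with $g_q\geq c>0$, the map $S:\calx\to\caly$ is smooth. Its first two derivatives are bounded by a fixed polynomial in $\|g\|_\calx$.
\end{enumerate}
For (d), note that in a chart $r^2S(g)$ is a sum of terms $F(g_q)*\partial^2g_q$ and $F(g_q)*\partial g_q*\partial g_q$ with $F$ smooth.

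\subsection{The Approximate Solutions}
Let $H(z)$ be a Hermitian form close to $|z|^2$. Let $\omega_H=\ddb H$, with Laplacian $\Delta_H$, and put
$$\Psi_H=\epsilon^2\,\Phi\bigl(\log(H/\epsilon^2)\bigr)-H .$$
Then $\omega_H+\ddb\Psi_H$ is a linear pullback of $\epsilon^2\omega_Z$, so it is scalar-flat. By \eqref{asym} we can choose the additive constant in $\Phi$ so that $\Psi_H=G_H+O(\epsilon^{2n}|z|^{2-2n})$ for $|z|\geq\epsilon$, where
$$G_H=-\frac{(n-\beta)\,\epsilon^{2n-2}}{(n-1)(n-2)}H^{2-n}\quad(n\geq3),\qquad G_H=(2-\beta)\epsilon^2\log\frac H{\delta^2}\quad(n=2).$$
In both cases $\Delta_HG_H=\frac{n-\beta}{n-1}\epsilon^{2n-2}H^{1-n}$. So $\Delta_H^2G_H$ is $-\kappa$ times the Dirac mass, with respect to $\omega_H^n/n!$.

Let $\chi_t(z)=\chi_1(z/t)$ be a cutoff equal to $1$ for $|z|\leq t$ and supported in $|z|<2t$. Put $b_H=\Delta_H^2(\chi_\delta G_H)$ for $z\neq0$. This function is supported in $\delta\leq|z|\leq2\delta$. It is bounded together with all derivatives in $z/\delta$ and $H$. Since the distribution $\Delta_H^2(\chi_\delta G_H)$ has integral zero,
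\begin{equation}\label{mass}
\int b_H\,\frac{\omega_0^n}{n!}=\frac{\kappa}{\det H}.
\end{equation}

For $\varphi\in C^{4,\alpha}(N)$ with small $C^2$ norm, let $H_i$ be the Hermitian form of $\omega_\varphi$ at $p_i$. Define
$$\Omega(\varphi)=\pi^*\omega_\varphi+\sum_i\ddb(\chi_\delta\Psi_{H_i}),\qquad\calf(\varphi)=S(\omega_\varphi)-\sum_ib_{H_i},$$
where the $i$th term is taken in the $i$th ball and the first formula holds away from the $E_i$. By Lemma \ref{charts} and the Poincar\'e--Lelong formula, $\Omega(\varphi)$ extends to a closed form on $\tN$ in the class of Theorem \ref{orb}. Its derivative is $D\Omega(\varphi)\dot\varphi=\ddb u$, where
$$u=\pi^*\dot\varphi+\sum_i\chi_\delta\,\bigl(\epsilon^2\Phi'(\log(H_i/\epsilon^2))-H_i\bigr)\dot H_i/H_i$$
is a $C^{4,\alpha}$ function on $\tN$.

\begin{lemma}\label{glue}
Suppose that $\|\varphi\|_{C^2}$ is small and that $A=1+\|\varphi\|_{C^{4,\alpha}}\leq\delta^{-1/2}$. Then $\Omega(\varphi)_q\geq c>0$ for all $q$, and $\|\Omega(\varphi)\|_\calx\leq CA$. The derivative $D\Omega(\varphi):C^{4,\alpha}(N)\to\calx$ is uniformly bounded. The error $\cale(\varphi)=S(\Omega(\varphi))-\pi^*\calf(\varphi)$ satisfies
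$$\|\cale(\varphi)\|_\caly+\|D\cale(\varphi)\|_{C^{4,\alpha}\to\caly}\leq CA^3\delta^{1/n}.$$
\end{lemma}

\begin{proof}
Outside the balls $|z|<2\delta$ we have $\Omega=\omega_\varphi$ and $\cale=0$. In a chart meeting one of them, write
$$\Omega=\omega_H+h+\gamma,\qquad h=\omega_\varphi-\omega_H,\quad\gamma=\ddb(\chi_\delta\Psi_H).$$
Since $h$ vanishes at $p_i$, we have $h_q=O(Ar)$ in $C^{2,\alpha}$. In a chart that is not inner, $\gamma_q=O(\varrho)$ in $C^{2,\alpha}$, and both $(\omega_H)_q$ and $(\omega_H+\gamma)_q$ are uniformly positive. In an inner chart $\varrho\asymp1$, and $(\omega_H+\gamma)_q$ is uniformly positive and uniformly smooth, also as a function of $H$. To see this, replace $s$ by $s+\log(H/|z|^2)$ in the proof of Lemma \ref{charts}. With (a) and (b) this gives the assertions about $\Omega$.

In an inner chart $S(\omega_H+\gamma)=0$. So $r^2S(\Omega)=O(A\epsilon)$ in $C^\alpha$, while $r^2\calf=O(A^3\epsilon^2)$. In the other charts we use $S(\omega_H)=0$ to write
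$$S(\Omega)-S(\omega_\varphi)-S(\omega_H+\gamma)=\int_0^1\!\!\int_0^1D^2S(\omega_H+t_1h+t_2\gamma)(h,\gamma)\,dt_1dt_2 .$$
This is $r^{-2}O(Ar\varrho)$ in $C^\alpha$, so it contributes $O(A\delta)$ to $\|\cale\|_\caly$. The term $S(\omega_H+\gamma)$ vanishes for $|z|\leq\delta$. Where $r\asymp\delta$, it equals
$$-\Delta_H^2(\chi_\delta\Psi_H)+O(\varrho^2/r^2)=-b_H+O(\epsilon^2/\delta^2+\delta^2).$$
As $\epsilon^2/\delta^2\asymp\delta^{2/(n-1)}$, this proves the bound on $\cale$.

These identities hold for every $\varphi$, so we may differentiate them. For a variation of unit $C^{4,\alpha}$ norm, the variation of $H$ is $O(1)$. The variations of $h_q$, $\gamma_q$ and $\Psi_H-G_H$ obey the same bounds as those quantities. This gives the bound on $D\cale$.
\end{proof}

\subsection{The Averaged Equation}
By \eqref{equi} and \eqref{mass}, $\calf(\varphi)$ is weakly close to $S(\omega_\varphi)-\mu\,\omega^n/\omega_\varphi^n$. At $\varphi=0$ the latter expression equals $\sigma$, and its derivative is $-P$, where
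$$P=\call_\omega-\mu\Delta .$$
Since $d\mu=dS(\omega)$, the terms involving $dS$ in \eqref{ibp} cancel, and we obtain
\begin{equation}\label{positive}
\int\varphi\,P\varphi=\int|\cald\varphi|^2+\int\mu|\partial\varphi|^2,\qquad\int P\varphi=0 .
\end{equation}
The operator $P$ is elliptic of index zero. So for each $\psi\in C^\alpha(N)$ there is a unique solution of $P\varphi+c=\psi$ with $c$ constant and $\int\varphi=0$. It satisfies $\|\varphi\|_{C^{4,\alpha}}+|c|\leq C\|\psi\|_{C^\alpha}$, and we write $\varphi=P^{-1}\psi$. Define the weak norm
$$\|\psi\|_-=\sup\Bigl\{\Bigl|\int f\psi\Bigr|:\|f\|_{C^1}\leq1\Bigr\}.$$

\begin{lemma}\label{weak}
If $\|\psi\|_{C^\alpha}\preceq1$ and $\|\psi\|_-\preceq\delta^t$, then $|c|\preceq\delta^t$ and $\|P^{-1}\psi\|_{C^{3,\alpha}}\preceq\delta^{\nu t}$.
\end{lemma}

\begin{proof}
The constant $c$ is the mean of $\psi$. By \eqref{positive} and the Poincar\'e inequality, $\|\varphi\|_{L^2}^2\leq C\|\psi\|_-\|\varphi\|_{C^1}\preceq\delta^t$. Now use the interpolation inequality $\|\varphi\|_{C^{3,1/2}}\leq C\|\varphi\|_{C^4}^{1-2\nu}\|\varphi\|_{L^2}^{2\nu}$.
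\end{proof}

\begin{proposition}\label{macro}
There is a smooth function $\varphi_0$ on $N$ with
$$\|\varphi_0\|_{C^{4,\alpha}}\preceq1,\qquad\|\varphi_0\|_{C^{3,\alpha}}+\|\calf(\varphi_0)-\sigma\|_{C^\alpha}\preceq\delta^{\theta}.$$
There is also a linear map $\psi\mapsto(\varphi,c)$ on $C^\alpha(N)$ with
$$\|\varphi\|_{C^{4,\alpha}}+|c|\preceq\|\psi\|_{C^\alpha},\qquad\|-D\calf(\varphi_0)\varphi+c-\psi\|_{C^\alpha}\preceq\delta^\theta\|\psi\|_{C^\alpha}.$$
\end{proposition}

\begin{proof}
Let $I$ denote the form $|z|^2$. The function $\psi_0=\calf(0)-\sigma=\mu-\sum b_I$ satisfies $\|\psi_0\|_{C^\alpha}\preceq1$. By \eqref{equi} and \eqref{mass}, $\|\psi_0\|_-\leq C\delta^{1/2}$. Put $\varphi_0=P^{-1}\psi_0$ and $h_0=\ddb\varphi_0$. Lemma \ref{weak} gives
$$\|h_0\|_{C^{2,\alpha}}\preceq1,\qquad\|h_0\|_{C^{1,\alpha}}\preceq\delta^{\nu/2}.$$
By \eqref{expand}, $\calf(\varphi_0)-\sigma$ agrees with $\psi_0-\call_\omega\varphi_0$ up to an error $\preceq\delta^{\nu/2}$ in $C^\alpha$. The latter function is the mean of $\psi_0$ minus $\mu\Delta\varphi_0$, so it is also $\preceq\delta^{\nu/2}$. This proves the first assertion.

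Differentiating \eqref{expand} at $h_0$ gives $-D\calf(\varphi_0)=P+K+K'$. Here $K':C^{4,\alpha}\to C^\alpha$ has norm $\preceq\delta^{\nu/2}$, and
$$K\varphi=\mu\Delta\varphi+\sum_iDb_I\bigl(\varphi_{j\bar k}(p_i)\bigr)+\nabla^2h_0*\ddb\varphi ,$$
where $Db_I$ is the derivative of $b_H$ at $H=I$. Clearly $\|K\varphi\|_{C^\alpha}\preceq\|\varphi\|_{C^3}$. By \eqref{mass} the $i$th summand has Euclidean integral $-\kappa\Delta\varphi(p_i)$. So by \eqref{equi} the first two terms together have weak norm at most $C\delta^{1/2}\|\varphi\|_{C^3}$. One integration by parts shows that the last term has weak norm $\preceq\delta^{\nu/2}\|\varphi\|_{C^3}$. By Lemma \ref{weak}, $P^{-1}K$ has norm $\preceq\delta^\theta$ on $C^3(N)$.

Thus $\varphi=(1+P^{-1}K)^{-1}P^{-1}\psi$ is defined, and it solves $(P+K)\varphi+c=\psi$ for some constant $c$. The Schauder estimate for $P\varphi+c=\psi-K\varphi$ gives the bound on $(\varphi,c)$. The remaining error is $K'\varphi$.
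\end{proof}

\subsection{Proof of Theorem \ref{orb}}
Put $\tilde\omega=\Omega(\varphi_0)$ and $\widetilde\call=\call_{\tilde\omega}$. By Lemma \ref{glue} and Proposition \ref{macro}, the form $\tilde\omega$ is uniformly positive, and
\begin{equation}\label{approx}
\|\tilde\omega\|_\calx\preceq1,\qquad\|S(\tilde\omega)-\sigma\|_\caly\preceq\delta^\theta .
\end{equation}
We first construct a right inverse of $(u,c)\mapsto\widetilde\call u+c$. Let $\|\psi\|_\caly=1$, and let $\call'=\epsilon^{-4}\call_Z$ be the operator of $\epsilon^2\omega_Z$. Since $\delta/\epsilon\ll m^{1/3}$, Proposition \ref{linear} gives functions $v_i$ on the $i$th ball with
$$\call'v_i=\chi_{\delta/4}\psi,\qquad\|v_i\|_{4,\alpha;q}\preceq r^2\varrho .$$
Put $u_1=\sum\chi_{\delta/2}v_i$. Then $(\ddb u_1)_q\preceq\varrho$ in $C^{2,\alpha}$, so $\|\ddb u_1\|_\calx\preceq1$ by (b). On the support of $u_1$ we have $(\tilde\omega-\epsilon^2\omega_Z)_q\preceq\delta^\theta$ in $C^{2,\alpha}$, because $|H_i-I|\preceq\delta^\theta$. Hence
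$$\|\widetilde\call u_1-\call'u_1\|_\caly\preceq\delta^\theta .$$

The function $\psi'=\psi-\call'u_1$ vanishes for $|z|\leq\delta/4$, so $\|\psi'\|_{C^\alpha(N)}\preceq1$ by (c). Apply Proposition \ref{macro} to $\psi'$ to obtain $(\varphi,c)$. Let $u_2$ be the function given above with $\ddb u_2=D\Omega(\varphi_0)\varphi$. By Lemma \ref{glue} we have $\|\ddb u_2\|_\calx\preceq1$, and by the chain rule
$$\widetilde\call u_2=-\pi^*D\calf(\varphi_0)\varphi-D\cale(\varphi_0)\varphi .$$
Therefore $\|\widetilde\call(u_1+u_2)+c-\psi\|_\caly\preceq\delta^\theta$. All these steps are linear in $\psi$. A Neumann series now gives a linear map $\psi\mapsto(u_\psi,c_\psi)\in C^{4,\alpha}(\tN)\times\bbr$ with
$$\widetilde\call u_\psi+c_\psi=\psi,\qquad\|\ddb u_\psi\|_\calx+|c_\psi|\preceq\|\psi\|_\caly .$$

Write $S(\tilde\omega+\ddb u)=S(\tilde\omega)-\widetilde\call u+Q(u)$. The equation $S(\tilde\omega+\ddb u_\psi)=\sigma+c_\psi$ becomes
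$$\psi=S(\tilde\omega)-\sigma+Q(u_\psi).$$
Consider the right hand side on the ball $\|\psi\|_\caly\leq\delta^{\theta/2}$. There $\tilde\omega+\ddb u_\psi$ is uniformly positive. By (d) and \eqref{approx}, the map has Lipschitz constant $\preceq\delta^{\theta/2}$, and its value at $0$ is $\preceq\delta^\theta$. For large $m$ it is a contraction of the ball, so it has a fixed point. The resulting metric is smooth by elliptic regularity in the uniformizing charts, and $c_\psi\to0$. \qed

\section{Applications}

Lifting these metrics to the circle bundles gives our main result.

\begin{theorem}\label{main}
Let $M$ be a compact quasi-regular Sasaki manifold of dimension $2n+1\geq5$, with transverse K\"ahler form $\omega$. Let $\sigma_0<\min S(\omega)$, and prescribe the parity of $m$. Then for every sufficiently large $k$, the manifold $M_{k,m}$ obtained by surgery on $k$ principal Reeb orbits admits a quasi-regular cscS metric. Its transverse scalar curvature $S$ tends to $\sigma_0$ as $k\to\infty$.
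\end{theorem}

\begin{proof}
We have $\kappa_m\to0$ and $\kappa_{m+2}/\kappa_m\to1$. So we can choose $m=m(k)\to\infty$, of the given parity, with $k\kappa_m\to\int_N(S(\omega)-\sigma_0)\,dV$. Theorem \ref{orb} gives a K\"ahler metric of constant scalar curvature in $2\pi c_1(\widetilde L)$. By Lemma \ref{surgery} it lifts to a cscS metric on the smooth manifold $M_{k,m}$.
\end{proof}

Every Sasaki manifold has a quasi-regular structure, so Lemma \ref{top} gives

\begin{corollary}\label{sum}
Let $M$ be a compact simply connected Sasaki manifold of dimension $2n+1\geq5$. For one of the two linear $S^{2n-1}$-bundles $W$ over $S^2$, the manifold $M\#kW$ admits a cscS metric for all sufficiently large $k$. If $n$ is odd, or if $M$ is not spin, this holds for both bundles, and in particular for $M\#k(S^2\times S^{2n-1})$.
\end{corollary}

We can also control the sign of the scalar curvature.

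\begin{corollary}\label{cone}
The metrics in Corollary \ref{sum} can always be chosen with negative transverse scalar curvature. If $M$ is a positive Sasaki manifold, they can also be chosen so that their K\"ahler cones are scalar-flat.
\end{corollary}

\begin{proof}
For the first statement take $\sigma_0<0$. A positive Sasaki manifold has a Sasaki metric of positive transverse Ricci curvature, by the transverse Yau theorem \cite{ElK90}. We may assume that it is quasi-regular, and then take $\sigma_0>0$. After a transverse homothety, the transverse scalar curvature of the resulting metric equals that of the round sphere. This is the condition for the cone to be scalar-flat.
\end{proof}

\begin{remark}
These metrics are quasi-regular, so they are all valid inputs for Theorem 3.2 of \cite{BT22}. Thus the $S^3_{\bf w}$ joins with $M_{k,m}$ have cscS rays, whether or not $M$ is stable.
\end{remark}

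\section{Relation with K-stability}

We end by showing that Theorem \ref{main} is false without the surgeries. The instability that we use is due to Ross \cite{Ros06} and to Panov and Ross \cite{PR09}. The point here is that the topology forces it on every Sasakian structure.

\begin{theorem}\label{obstruction}
For every $n\geq2$ there is a compact Sasaki manifold $M^{2n+1}$ such that no closed manifold homotopy equivalent to $M$ admits an extremal Sasaki metric. In particular, $M$ has no cscS metric.
\end{theorem}

\begin{proof}
Let $C$ be a curve of genus $2$. On $C^n$ let $F_j$ be the class of a fiber of the $j$th projection, and let $\Gamma$ be the pullback of the diagonal of the first two factors. The class $\Gamma+F_1+F_2$ is nef, so
$$e=q(\Gamma+F_1+F_2)+F_1+\dots+F_n$$
is ample for every positive integer $q$. We take $q$ large, and let $M$ be the corresponding circle bundle. It is aspherical. The center of $\pi_1(M)$ is the infinite cyclic group generated by the fiber, and the quotient is $\pi_1(C)^n$. Let $M'$ be a Sasaki manifold homotopy equivalent to $M$.

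\smallskip\noindent\emph{$M'$ is regular.} If a torus acts effectively on a closed aspherical manifold, its fundamental group injects into the center \cite{CR72}. So the Reeb flow is a circle action, and it lifts to a free proper $\bbr$-action on the universal cover. The quotient $X$ is a contractible manifold, on which $G=\pi_1(M')/\pi_1(S^1)$ acts properly and effectively.

Suppose that $\pi_1(S^1)$ is not the whole center. Then $G$ has a central subgroup of prime order $p$. By Smith theory its fixed set is a $\bbz_p$-acyclic proper submanifold of $X$. The preimage of this set in the universal cover is invariant under $\pi_1(M')$. Its quotient is a submanifold of lower dimension with the same $\bbz_p$-homology as $M'$, which is impossible. Hence $G=\pi_1(C)^n$. This group is torsion free, so $N'=X/G$ is an aspherical K\"ahler manifold. The Euler class of $M'\to N'$ is the class of the group extension, which is $\pm e$.

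\smallskip\noindent\emph{The quotient is a product.} A surjection from the fundamental group of a compact K\"ahler manifold onto a surface group of genus at least $2$, with finitely generated kernel, is induced by a holomorphic map to a curve of that genus \cite{Cat03}. We obtain a holomorphic homotopy equivalence $N'\to C_1\times\dots\times C_n$. It has degree one and contracts no curve, so it is an isomorphism.

As $\pm e$ is a K\"ahler class on $N'$, the homotopy equivalences $C_j\simeq C$ all preserve or all reverse the orientation. The K\"unneth component of this class in $H^1(C_1)\otimes H^1(C_2)$ is therefore $q$ times an isomorphism of polarized integral Hodge structures. Curves of genus $2$ are hyperelliptic, so by Torelli's theorem this isomorphism comes from an isomorphism $C_1\cong C_2$. Thus the K\"ahler class of $N'$ is given by the same formula as $e$.

\smallskip\noindent\emph{The class is unstable.} There are no holomorphic vector fields on $N'$, so an extremal metric would have constant scalar curvature. The polarized manifold $N'$ would then be K-semistable \cite{Don05}. So would its factor $C_1\times C_1$, since taking a product with a trivial test configuration preserves the sign of the Donaldson--Futaki invariant. This factor has the polarization $\mathsf L=\Gamma+(1+1/q)(F_1+F_2)$, and we write $\mathsf K$ for its canonical class. By \cite{RT06}, K-semistability implies
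$$\frac{3\bigl(2\,\mathsf L\cdot\Gamma-c\,(\mathsf K\cdot\Gamma+\Gamma^2)\bigr)}{2c\,(3\,\mathsf L\cdot\Gamma-c\,\Gamma^2)}\ \geq\ -\frac{\mathsf K\cdot\mathsf L}{\mathsf L^2}$$
whenever $c>0$ and $\mathsf L-c\Gamma$ is ample. We may take $c=\frac12$. We have $\Gamma^2=-2$, $\mathsf K\cdot\Gamma=4$ and $\mathsf L\cdot\Gamma=2/q$. As $q\to\infty$ the left side tends to $-3$ and the right side to $-2$. This is a contradiction for large $q$, and the choice of $q$ does not depend on $M'$.
\end{proof}

\begin{remark}
These examples are aspherical. We have not decided whether the connected sum in Corollary \ref{sum} is ever necessary for a simply connected manifold. Also, when $n$ is even and $M$ is spin, our surgeries produce only one of the two bundles $W$. The other would require weighted blow-ups with unequal weights.
\end{remark}

\end{document}
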